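# Long-time asymptotics for the porous medium equation: A central limit theorem and its critical dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the long-time behavior of the porous medium equation when the initial values on the unit cells of $\mathbb R^N$ are independent and identically distributed, with mean zero and finite variance. For every $m>1$ and every $N$, the solution decays exactly like $t^{-N/(N(m-1)+4)}$. For $N\le3$, the rescaled solution converges in law to a universal self-similar random field, the unique solution emanating from white noise. This field is not Gaussian, and we find the exponent of its tails. The uniqueness statement is false in every dimension $N\ge4$. Behind this dichotomy is a sharp deterministic threshold: solutions of size $t^{-\theta}$ are determined by their initial trace if $\theta<1/m$, whereas every distribution is the trace of infinitely many solutions of size $t^{-1/m}$, up to a logarithm.

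## 1. Introduction

This paper concerns the large-time behavior of solutions to
$$\partial_t\rho=\Delta\Phi(\rho)\quad\text{in }\mathbb R^N,\qquad \Phi(s)=|s|^{m-1}s,\quad m>1, \tag{1}$$
whose initial data are random and extend over the whole space. A sign-changing solution describes two species that spread by nonlinear diffusion and annihilate on contact.

For nonnegative data of finite mass, the asymptotics are understood in great detail. The attractor is the Barenblatt solution, whose length scale is $t^\alpha$ with
$$\alpha=\frac1{N(m-1)+2}.$$
Convergence in several dimensions goes back to Friedman & Kamin [14], and rates were found by Carrillo & Toscani [11] and Otto [19]. Seis [21] diagonalized the linearization at the attractor and later derived higher order asymptotics [22], extending one-dimensional work of Angenent [1]; see also [15]. These results are often compared to the central limit theorem.

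For bounded data of infinite mass there is no attractor: Vázquez & Zuazua [25] showed that the rescaled orbit of a single solution can accumulate at a large set of profiles. One can still ask what happens for *typical* data. We take
$$\rho(0,x)=\xi_z\quad\text{for }x\in z+[0,1)^N,\ z\in\mathbb Z^N,\qquad (\xi_z)\text{ i.i.d.},\quad \mathbb E\xi_0=0,\quad\mathbb E\xi_0^2=1 . \tag{2}$$
Other variances reduce to this one by scaling. The mean of the datum is precisely the value at which (1) degenerates, so linearization gives no information. The solution forms positive and negative domains, which coarsen as time proceeds.

The *dynamic scaling hypothesis* [10] predicts that such a pattern becomes statistically self-similar and forgets its microscopic law. For nonlinear conservative dynamics in several dimensions, rigorous results are typically one-sided bounds on the coarsening rate, as in Kohn & Otto [16]. For (1), we prove two-sided bounds in all dimensions and the full scaling hypothesis for $N\le3$. The assumptions are those of the classical central limit theorem.

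The closest earlier work concerns other models. The exponents follow from the fluctuation heuristics for two-species annihilation [23], which Bramson & Lebowitz [9] justified for independent random walks with equal jump rates. There, the difference of the two densities diffuses linearly. Bou-Rabee & Panagiotis [8] treat the critical divisible sandpile, a lattice analogue of (1) with the convex nonlinearity $\Phi(s)=s_+$. They identify its scaling limit in dimensions up to three as the value of an optimal stopping problem, and dimension four is critical there too. We also mention Burgers' equation with white noise data [2] and the Allen–Cahn equation with random data [20].

One question remains open. For $N\ge4$ we obtain the sharp rate and nontrivial subsequential limits, but we neither prove nor disprove that the limit is unique. We do show that the initial trace and the natural bounds cannot single it out.

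### 1.1. Rescaling

The average of the datum (2) over a cube of side $L$ is of order $L^{-N/2}$. The invariance of (1) that respects this size is
$$\rho_L(t,x)=L^{N/2}\rho(L^{1/\beta}t,Lx),\qquad \beta=\frac{2}{N(m-1)+4}. \tag{3}$$
Thus we expect domains of size $t^\beta$ and amplitudes of size $t^{-\gamma}$, where $\gamma=N\beta/2$. We record that
$$(m-1)\gamma=1-2\beta,\qquad (m-1)N\alpha=1-2\alpha,\qquad \gamma<N\alpha .$$
As $L\to\infty$, the datum $\rho_L(0)$ tends to white noise, that is, to the random distribution $\zeta$ for which $\zeta(\varphi)$ is a centered Gaussian of variance $\|\varphi\|_{L^2}^2$.

### 1.2. The dual equation

White noise is not a measure, so it lies outside the classical Cauchy theory. If we write $\rho=\Delta W$, then (1) becomes the dual equation $\partial_tW=\Phi(\Delta W)$, studied by Bernis, Hulshof & Vázquez [5]. It has a maximum principle. A solution of size $t^{-\gamma}$ has a potential that is continuous up to $t=0$ if $m\gamma<1$, and
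$$1-m\gamma=\frac{4-N}{N(m-1)+4}. \tag{4}$$
This is the origin of the critical dimension.

## 2. Rigorous part

A *solution* is a continuous function on $(0,\infty)\times\mathbb R^N$ that satisfies (1) in distributions. It has *trace* $\zeta$ if $\rho(t)\to\zeta$ in $\mathcal D'(\mathbb R^N)$ as $t\downarrow0$. We call it *admissible* if, for all $\varepsilon>0$ and $T<\infty$,
$$\sup_{0<t\le T,\ x\in\mathbb R^N} t^{\gamma+\varepsilon}(1+|x|)^{-\varepsilon}|\rho(t,x)|<\infty .$$
The space $\mathcal C$ of continuous functions on $(0,\infty)\times\mathbb R^N$ carries the topology of locally uniform convergence.

The classical properties (A1)–(A4) of the solution semigroup $S(t)$ are collected in the appendix. They apply almost surely to the datum (2), and $\rho$ denotes the resulting random solution unless stated otherwise.

If the law of a random field $f$ is invariant under a lattice of translations, $\langle f\rangle$ denotes the average of $\mathbb Ef$ over a period cell. By the ergodic theorem, $\langle|\rho(t)|^p\rangle$ is also the spatial average of $|\rho(t)|^p$ in almost every single realization. Constants $c,C>0$ depend only on $m$ and $N$, unless indicated otherwise.

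### 2.1. Main results

**Theorem 1 (Central limit theorem).** *Let $m>1$ and $N\le3$.*

(i) *Almost every realization of white noise is the trace of exactly one admissible solution $\rho_*$, which depends measurably on the noise. The law of $\rho_*$ is invariant under Euclidean motions, under a change of sign, and under the rescaling (3).*

(ii) *For every law in (2), $\rho_L$ converges to $\rho_*$ in law in $\mathcal C$ as $L\to\infty$. Moreover,*
$$\lim_{t\to\infty}t^{p\gamma}\langle|\rho(t)|^p\rangle=\mathbb E|\rho_*(1,0)|^p\in(0,\infty)$$
*for $1\le p<2$, and for all $p\ge1$ if $\xi_0$ is bounded.*

(iii) *For $\lambda\ge1$,*
$$e^{-C\lambda^{1/\beta}}\le\mathbb P\big(|\rho_*(1,0)|>\lambda\big)\le Ce^{-c\lambda^{1/\beta}} .$$

Since $1/\beta=2+N(m-1)/2>2$, the limit is not Gaussian. For $m=N=2$, for instance, domains grow like $t^{1/3}$, amplitudes decay like $t^{-1/3}$, and the tail exponent is $3$.

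**Theorem 2 (Sharp rate in every dimension).** *Let $m>1$ and $N\ge1$. Then*
$$\langle\rho(t)^2\rangle^{1/2}\le Ct^{-\gamma}\quad\text{for all }t>0,\qquad \liminf_{t\to\infty}t^\gamma\langle|\rho(t)|\rangle\ge c .$$
*Every sequence $\rho_{L_j}$ with $L_j\to\infty$ is tight in $\mathcal C$. Each limit $\rho_\infty$ is almost surely an admissible solution. For $\varphi\in C_c^\infty$, the variable $\int\rho_\infty(t)\varphi\,dx$ converges in law, as $t\downarrow0$, to a centered Gaussian of variance $\|\varphi\|_{L^2}^2$.*

The last result is deterministic.

**Theorem 3 (Threshold for uniqueness).** *Let $m>1$ and $N\ge1$.*

(i) *Let $0\le\theta<1/m$. Consider the solutions that satisfy, for every $T$, a bound $|\rho(t,x)|\le C_Tt^{-\theta}(1+|x|)^{1/m}$ for $t\le T$. Each of them has a trace, and two of them with the same trace coincide.*

(ii) *Every $\zeta\in\mathcal D'(\mathbb R^N)$ is the trace of infinitely many solutions with*
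$$\sup_{t>0,\ x\in\mathbb R^N}\frac{t\,|\rho(t,x)|^m}{1+|\log t|}<\infty .$$

By (4), admissible solutions fall under (i) if $N\le3$, and the solutions in (ii) are admissible if $N\ge4$. Hence *white noise is the trace of a unique admissible solution if and only if $N\le3$.*

The proofs are organized as follows. In Subsection 2.2 we show that the mass in a cube concentrates at all times as well as it does initially. Subsection 2.3 turns this into decay estimates and proves Theorem 2. Theorem 3(i) and Theorem 1 are proved in Subsection 2.4, and Theorem 3(ii) in Subsection 2.5.

### 2.2. Fluctuations of the mass

For bounded $\xi_0$ we argue by *periodization*: we replace the datum by the $2n$-periodic extension of its restriction to $[-n,n)^N$. The resulting solution has a $\mathbb Z^N$-invariant law. By (A1), it converges boundedly to $\rho$ as $n\to\infty$.

In this way (A3) gives $\langle\rho(t)\rangle=0$. It also gives
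$$\langle|\rho(t)-\tilde\rho(t)|\rangle\le\mathbb E|\xi_0-\tilde\xi_0| \tag{5}$$
if $\rho,\tilde\rho$ are generated by i.i.d. pairs $(\xi_z,\tilde\xi_z)$. By truncation, (A1) and Fatou's lemma, (5) extends to integrable variables.

**Proposition 1 (Concentration).** *Assume $|\xi_0|\le M$, $\mathbb E\xi_0=0$ and $\mathbb E\xi_0^2\le1$. Let $t\ge0$.*

(i) *If $g$ is monotone and $1$-Lipschitz, $Q$ is any axis-parallel cube of integer side, and $0<\lambda\le1/(2M)$, then*
$$\log\mathbb E\exp\Big(\lambda\int_Qg(\rho(t))\,dx\Big)\le\lambda|Q|\big(\langle g(\rho(t))\rangle+\lambda\big).$$

(ii) *If $g$ is Lipschitz and $\psi\in C_c(\mathbb R^N)$, then*
$$\operatorname{Var}\int g(\rho(t))\psi\,dx\le\operatorname{Lip}(g)^2\sup_x\sum_{z\in\mathbb Z^N}\psi(x+z)^2 .$$

The difficulty is that, at late times, the mass in $Q$ depends on many more than $|Q|$ variables. The next lemma trades fluctuations for a small shift of the mean, whose effect is controlled by conservation of mass. Its tensorization is in the spirit of Maurey [17].

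**Lemma 1 (Tilting).** *Let $\xi_1,\dots,\xi_k$ be independent and centered, with $|\xi_i|\le M$. Let $F:[-M,M]^k\to\mathbb R$ be nondecreasing and $1$-Lipschitz in each variable. Then, for $0<\lambda\le1/(2M)$,*
$$\log\mathbb Ee^{\lambda F}\le\lambda\,\mathbb E\Big[F\prod_{i=1}^k(1+\lambda\xi_i)\Big].$$

*Proof of Lemma 1.* Let $k=1$, and let $\xi'$ be an independent copy of $\xi$. The hypotheses on $F$ give
$$\operatorname{Var}F=\tfrac12\mathbb E(F(\xi)-F(\xi'))^2\le\tfrac12\mathbb E\big[(F(\xi)-F(\xi'))(\xi-\xi')\big]=\mathbb E[F\xi].$$
We have $\lambda|F-\mathbb EF|\le1$, and $e^y\le1+y+y^2$ for $|y|\le1$. Therefore
$$\log\mathbb Ee^{\lambda F}\le\lambda\mathbb EF+\lambda^2\operatorname{Var}F\le\lambda\mathbb E[F(1+\lambda\xi)].$$
For general $k$, apply this in the last variable. Since $1+\lambda\xi_k$ is a probability density, averaging $F$ against it preserves the hypotheses in the remaining variables. Conclude by induction. ∎

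*Proof of Proposition 1.* It suffices to consider the periodized solution, with $n$ so large that $Q$ and the support of $\psi$ fit into one period.

(i) Replacing $\xi$ by $-\xi$ if necessary, we may assume that $g$ is nondecreasing. Raising one $\xi_z$ by $s$ raises $\rho(t)$ pointwise, and raises its integral over the torus by $s$. Thus Lemma 1 applies to $F=\int_Qg(\rho(t))\,dx$. It bounds the left-hand side by $\lambda|Q|\langle g(\rho'(t))\rangle$, where $\rho'$ is generated by i.i.d. variables with the tilted law $(1+\lambda\xi_0)\,d\mathbb P$.

The tilted law has mean at most $\lambda$. It stochastically dominates the original law, because $\mathbb E[\xi_01_{\xi_0>s}]\ge0$ for all $s$. We can therefore couple so that $\rho'\ge\rho$, and then
$$\langle g(\rho')\rangle\le\langle g(\rho)\rangle+\langle\rho'-\rho\rangle\le\langle g(\rho)\rangle+\lambda .$$

(ii) Let $d_z$ be the change of $g(\rho(t))$ when $\xi_z$ is replaced by an independent copy $\xi_z'$. By $L^1$ contraction, $\|d_0\|_{L^1}\le\operatorname{Lip}(g)|\xi_0-\xi_0'|$. The Efron–Stein inequality [7, Ch. 3], translation invariance and the Cauchy–Schwarz inequality bound the variance by
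$$\tfrac12\sum_z\mathbb E\Big(\int d_z\psi\Big)^2=\tfrac12\mathbb E\sum_z\Big(\int d_0(x)\psi(x+z)\,dx\Big)^2\le\tfrac12\mathbb E\|d_0\|_{L^1}^2\,\sup_x\sum_z\psi(x+z)^2 .$$
Since $\mathbb E(\xi_0-\xi_0')^2\le2$, the claim follows. ∎

### 2.3. Decay estimates and compactness

**Proposition 2 (Moments).** *Under the assumptions of Proposition 1, for $p\ge2$ and $t>0$,*
$$\langle|\rho(t)|^p\rangle^{1/p}\le C_p\big(t^{-\gamma}+M^{2\alpha}t^{-N\alpha}\big).$$
*For $p=2$ the second term can be omitted, and $\xi_0$ need not be bounded.*

The second term is the height of a Barenblatt solution of mass $M$. The next two propositions assume only (2).

**Proposition 3 (Tails).** *For all $\tau,\lambda>0$ and $x\in\mathbb R^N$,*
$$\limsup_{L\to\infty}\mathbb P\Big(\sup_{[\tau,2\tau]\times B_{\tau^\beta}(x)}|\rho_L|>\lambda\tau^{-\gamma}\Big)\le Ce^{-c\lambda^{1/\beta}}.$$

**Proposition 4 (Persistence of the large scales).** *For $\varphi\in C_c^\infty(\mathbb R^N)$ and $0<t\le1$,*
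$$\limsup_{L\to\infty}\mathbb E\Big|\int\big(\rho_L(t)-\rho_L(0)\big)\varphi\,dx\Big|\le C_\varphi t^\alpha .$$

We begin with a variant of Nash's argument [18].

**Lemma 2.** *Let $\rho$ be a periodic solution, possibly random, with uniformly bounded data, and let $\langle\cdot\rangle$ denote the expected average over a period. Let $p\ge2$, and let $A_R\rho(t,x)$ be the average of $\rho(t)$ over $x+[0,R]^N$. If $\langle|A_R\rho(t)|^p\rangle^{1/p}\le b$ for all $t$, then*
$$\langle|\rho(t)|^p\rangle^{1/p}\le2b+C_p(R^2/t)^{1/(m-1)} .$$

*Proof of Lemma 2.* Put $y(t)=\langle|\rho(t)|^p\rangle^{1/p}$, $q=p+m-1$ and $v=|\rho|^{q/2-1}\rho$. Since $q\ge2$, we have $|\rho(x)-\rho(x')|^q\le C_p|v(x)-v(x')|^2$. By Jensen's inequality,
$$(y-b)_+^q\le\langle|\rho-A_R\rho|^q\rangle\le C_pR^2\langle|\nabla v|^2\rangle .$$
By the energy inequality in (A3), $y$ is nonincreasing and $(y^p)'\le-c_pR^{-2}(y-b)_+^q$ almost everywhere.

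Suppose $y(t)>2b$. Then $y-b\ge y/2$ on $[0,t]$. On that interval, the nondecreasing function $y^{1-m}$ has derivative at least $c_pR^{-2}$ almost everywhere. Hence $y(t)^{1-m}\ge c_ptR^{-2}$. ∎

*Proof of Proposition 2.* Let $R$ be a positive integer and periodize with $2n\ge R$. Apply Proposition 1(i), which we proved for the periodized solution, with $g(s)=\pm s$ and $\lambda=\frac12\min\{R^{-N/2},M^{-1}\}$. This gives
$$\mathbb E\exp\big(\lambda R^N|A_R\rho(t,x)|\big)\le2e^{1/4}.$$
So Lemma 2 applies with $b=C_p(R^{-N/2}+MR^{-N})$. Letting $n\to\infty$, we find
$$\langle|\rho(t)|^p\rangle^{1/p}\le C_p\big(R^{-N/2}+MR^{-N}+(R^2/t)^{1/(m-1)}\big).$$
The bound extends to real $R\ge1$ by rounding, and it is trivial for $R<1$ because $|\rho|\le M$. Now choose $R=\max\{t^\beta,(M^{m-1}t)^\alpha\}$.

For $p=2$, let instead $\lambda\downarrow0$ in Proposition 1(i). This gives $\langle|A_R\rho|^2\rangle\le2R^{-N}$. Since also $\langle\rho(t)^2\rangle\le1$, the same argument with $R=t^\beta$ yields a bound without $M$. Unbounded $\xi_0$ are covered by the truncations $\xi^M$ defined next, (A1) and Fatou's lemma. ∎

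For general $\xi_0$, set
$$\xi_z^M=\xi_z1_{|\xi_z|\le M/2}-\mathbb E\big[\xi_z1_{|\xi_z|\le M/2}\big].$$
These variables satisfy the assumptions of Proposition 1. We take $M=\delta_LL^{N/2}$, where $\delta_L\le1$ tends to zero so slowly that
$$L^{N/2}\mathbb E|\xi_0-\xi_0^M|\le4\delta_L^{-1}\mathbb E\big[\xi_0^21_{|\xi_0|>M/2}\big]\longrightarrow0 .$$
Let $\tilde\rho_L$ be the rescaling (3) of the solution generated by $\xi^M$. Then (5) and Proposition 2 give
$$\sup_{t\ge0}\langle|\rho_L(t)-\tilde\rho_L(t)|\rangle\longrightarrow0, \tag{6}$$
$$\langle|\tilde\rho_L(t)|^p\rangle^{1/p}\le C_p\big(t^{-\gamma}+\delta_L^{2\alpha}t^{-N\alpha}\big)\le C_pt^{-N\alpha}\qquad(0<t\le1). \tag{7}$$

*Proof of Proposition 3.* Since $\tau^\gamma\rho_L(\tau t,\tau^\beta x)=\rho_{L\tau^\beta}(t,x)$, we may take $\tau=1$. The argument is the same for every center, so let $x=0$.

By (7), $\langle|\tilde\rho_L(1/2)|\rangle\le\kappa_0$ for some $\kappa_0=\kappa_0(m,N)\ge1$. Fix $\kappa\ge\kappa_0$, and let $L$ be so large that $2\kappa\delta_L\le1$. Apply Proposition 1(i) with $g(s)=s_\pm$ and with $\kappa L^{-N/2}$ in place of $\lambda$. By Markov's inequality, every axis-parallel cube $Q$ with side in $L^{-1}\mathbb N$ satisfies
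$$\mathbb P\Big(\int_Q|\tilde\rho_L(1/2)|\,dx>6\kappa|Q|\Big)\le2e^{-\kappa^2|Q|}.$$

Let $r=\Lambda\kappa^{(m-1)/2}$ with $\Lambda\ge1$. We use this estimate for cubes $Q_k\supset B_{2^kr}$ of side at most $2^{k+2}r$, $k\ge0$. Note that $\kappa^2r^N\ge\kappa^{1/\beta}$. Hence, outside an event of probability $Ce^{-\kappa^{1/\beta}}$, the norm $\mathcal N_r$ from the appendix satisfies
$$\mathcal N_r\big(\tilde\rho_L(1/2)\big)\le C\kappa r^{-2/(m-1)}=C\Lambda^{-2/(m-1)} .$$
Moreover, $\mathcal N_r\big(\rho_L(1/2)-\tilde\rho_L(1/2)\big)\to0$ in mean, by (6) and (12).

Fix $\Lambda=\Lambda(m,N)$ so large that (A2), started at time $1/2$, is valid for a time $3/2$. We obtain $|\rho_L|\le Cr^{2/(m-1)}\le C\kappa$ on $[1,2]\times B_1$, outside an event of probability $Ce^{-\kappa^{1/\beta}}+o(1)$. Small values of $\lambda$ are absorbed into the constant. ∎

*Proof of Proposition 4.* By (6), it suffices to estimate
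$$X=\int\big(\tilde\rho_L(t)-\tilde\rho_L(0)\big)\varphi\,dx=\int_0^t\!\!\int\Phi(\tilde\rho_L(s))\Delta\varphi\,dx\,ds .$$
The function $\mathbb E\tilde\rho_L(t)$ has period $1/L$ and mean zero. Thus $|\mathbb EX|\le C_\varphi L^{-1}\langle|\tilde\rho_L(t)|\rangle\to0$.

Let $\Phi_K$ agree with $\Phi$ on $[-K,K]$ and be constant on either side. Its Lipschitz constant is $mK^{m-1}$, and $|\Phi(u)-\Phi_K(u)|\le K^{m-p}|u|^p$ for $p\ge m$. After rescaling, Proposition 1(ii) reads
$$\operatorname{Var}\int\Phi_K(\tilde\rho_L(s))\Delta\varphi\,dx\le C_\varphi K^{2(m-1)} .$$
Choose $K=s^{-(1-\alpha)/(m-1)}$ and $p=m/\alpha$. Then $K^{m-1}=s^{\alpha-1}$ and $K^{m-p}s^{-N\alpha p}=1$. Using (7), we conclude that
$$\mathbb E|X-\mathbb EX|\le C_\varphi\int_0^t\big(K^{m-1}+K^{m-p}\langle|\tilde\rho_L(s)|^p\rangle\big)\,ds\le C_\varphi t^\alpha .\qquad∎$$

*Proof of Theorem 2.* *Step 1. The rate.* The upper bound is part of Proposition 2. By Lindeberg's theorem, $\int\rho_L(0)\varphi\,dx$ converges in law to a centered Gaussian of variance $\|\varphi\|_{L^2}^2$. Fix $\varphi\ne0$. Proposition 4 then provides $t_0=t_0(m,N)$ with
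$$c\le\liminf_{L\to\infty}\mathbb E\Big|\int\rho_L(t_0)\varphi\,dx\Big|\le C\liminf_{L\to\infty}\langle|\rho_L(t_0)|\rangle .$$
By (3), this is the lower bound.

*Step 2. Compactness.* By Proposition 3, the $\rho_{L_j}$ are bounded in probability on each compact set. Tightness follows from (A4) and the Arzelà–Ascoli theorem. A limit $\rho_\infty$ is almost surely a solution, since solutions form a closed subset of $\mathcal C$. Proposition 4 gives
$$\big|\mathbb Ee^{i\int\rho_\infty(t)\varphi}-e^{-\|\varphi\|_{L^2}^2/2}\big|\le C_\varphi t^\alpha ,$$
which proves the assertion about $t\downarrow0$.

*Step 3. Admissibility.* Let $Y_{\tau,x}$ be the supremum of $\tau^\gamma|\rho_\infty|$ over $[\tau,2\tau]\times B_{\tau^\beta}(x)$. Proposition 3 passes to the limit, so $\mathbb EY_{\tau,x}^p\le C_p$ for all $p\ge1$.

The cylinders with $\tau=2^{-j}T$, $j\ge1$, and $x\in N^{-1/2}\tau^\beta\mathbb Z^N$ cover $(0,T]\times\mathbb R^N$. If $\varepsilon p>N$, then
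$$\mathbb E\sum_{\tau,x}\tau^{\varepsilon p}(1+|x|)^{-\varepsilon p}Y_{\tau,x}^p\le C_{p,\varepsilon,T}\sum_\tau\tau^{\varepsilon p-N\beta}<\infty .$$
Hence the summands are almost surely bounded, which is admissibility. ∎

### 2.4. Case $N\le3$: Uniqueness and the central limit theorem

We need the maximum principle for the dual equation in the following form. It holds in every dimension.

**Lemma 3 (Maximum principle).** *Let $w$ be continuous on $[0,T]\times\mathbb R^N$, with $|w|\le C_0(1+|x|)$ and $w(0)\le0$. Suppose that, for $t>0$, $\partial_tw$ and the distributional Laplacian $\Delta w$ are continuous, and that*
$$\partial_tw=a\Delta w,\qquad0\le a\le C_0t^{-\sigma}(1+|x|^2),$$
*for some $\sigma<1$. Then $w\le0$.*

*Proof of Lemma 3.* Let $h=e^{B(t)}(1+|x|^2)$, where $B(0)=0$ and $B'=1+2NC_0t^{-\sigma}$. Then $\partial_th>a\Delta h$.

If $w$ were positive somewhere, then for small $\delta>0$ the function $w-\delta h$ would attain a positive maximum at a positive time. At that point $\partial_tw\ge\delta\partial_th$. Also $\Delta w\le\delta\Delta h$ there, by the mean value inequality and the continuity of the Laplacians. Thus $\delta\partial_th\le a\Delta w\le\delta a\Delta h$, a contradiction. ∎

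*Proof of Theorem 3(i).* Since $m\theta<1$, the function $\Phi(\rho)$ is locally integrable up to $t=0$. The distribution $\rho(t)-\Delta\int_0^t\Phi(\rho)\,ds$ is independent of $t$, and it is the trace.

If $\rho_1$ and $\rho_2$ have the same trace, put
$$w=\int_0^t\big(\Phi(\rho_1)-\Phi(\rho_2)\big)\,ds .$$
Then $w$ is continuous up to $t=0$, grows at most linearly, and satisfies $\Delta w=\rho_1-\rho_2$. Hence $\partial_tw=a\Delta w$ with $0\le a\le m\max_i|\rho_i|^{m-1}$. Lemma 3 applies to $\pm w$ with $\sigma=(m-1)\theta$. Thus $w=0$ and $\rho_1=\rho_2$. ∎

*Proof of Theorem 1.* *Step 1. Identification of the limit.* The admissible solutions form a Borel set $\mathcal A\subset\mathcal C$. Choose test functions $\varphi_1,\varphi_2,\dots$ that separate distributions. By (4) and Theorem 3(i), the map
$$\operatorname{Tr}:\mathcal A\to\mathbb R^{\mathbb N},\qquad\operatorname{Tr}u=\Big(\lim_{t\downarrow0}\int u(t)\varphi_j\,dx\Big)_j ,$$
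is well defined, Borel and injective. By the Lusin–Souslin theorem, its image is Borel and its inverse is Borel.

By Theorem 2, every subsequential limit $\rho_\infty$ lies almost surely in $\mathcal A$, and its trace is a white noise. Consequently, white noise lies almost surely in the image of $\operatorname{Tr}$. This gives the existence, uniqueness and measurability of $\rho_*$. It also shows that $\rho_\infty$ has the law of $\rho_*$, so the whole family $\rho_L$ converges.

The symmetries in (i) preserve $\mathcal A$ and the law of white noise. By uniqueness, they preserve the law of $\rho_*$.

*Step 2. Moments.* Let $U$ be uniform on $[0,1)^N$ and independent of $\xi$. Then $\rho_L(1,U/L)\to\rho_*(1,0)$ in law. For $L=t^\beta$,
$$\mathbb E|\rho_L(1,U/L)|^p=t^{p\gamma}\langle|\rho(t)|^p\rangle .$$
Proposition 2 provides uniform integrability in the stated ranges of $p$. The limit is positive by Theorem 2. This proves (ii).

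*Step 3. Tails.* The upper bound in (iii) follows from Proposition 3. It implies that $M_p:=(\mathbb E|\rho_*(1,0)|^p)^{1/p}\le Cp^\beta$ for $p\ge1$.

Let $\zeta$ be the trace of $\rho_*$. Fix a test function $\varphi\neq0$ and put $\varphi_R=R^{-N}\varphi(\cdot/R)$. Then
$$\zeta(\varphi_R)=\int\rho_*(1)\varphi_R\,dx-\int_0^1\!\!\int\Phi(\rho_*)\Delta\varphi_R\,dx\,dt .$$
Take $L^p(\mathbb P)$ norms. The left-hand side is Gaussian. On the right we use stationarity, self-similarity and $m\gamma<1$, and obtain
$$c\sqrt p\,R^{-N/2}\le M_p+CR^{-2}M_{mp}^m .$$
For $R=Kp^{(m-1)\beta/2}$, this becomes
$$M_p\ge\big(cK^{-N/2}-CK^{-2}\big)p^\beta .$$
Since $N<4$, a large choice of $K$ gives $M_p\ge cp^\beta$. By the Paley–Zygmund inequality,
$$\mathbb P\big(|\rho_*(1,0)|>M_p/2\big)\ge\tfrac14(M_p/M_{2p})^{2p}\ge e^{-Cp}.$$
It remains to take $p=C\lambda^{1/\beta}$. ∎

### 2.5. Case $N\ge4$: Non-uniqueness

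We now prove Theorem 3(ii), in any dimension. The dual equation turns a rapid oscillation of mean zero into a slowly varying function that we can prescribe. Repeating this at ever finer scales gives an inverse cascade. The architecture follows the non-uniqueness construction of Coiculescu & Palasek [12] for the Navier–Stokes equations. Here the errors are controlled by the maximum principle.

In this subsection $\|\cdot\|$ is the supremum norm. Let $\mathcal B$ be the space of bounded continuous functions with bounded distributional Laplacian. For $g\in\mathcal B$ put
$$T(t)g=g+\int_0^t\Phi\big(S(s)\Delta g\big)\,ds .$$
Then $\Delta T(t)g=S(t)\Delta g$, and $T$ is a semigroup on $\mathcal B$ that commutes with the addition of constants. Lemma 3 and scaling give
$$\|T(t)g-T(t)\tilde g\|\le\|g-\tilde g\|,\qquad T(t)(\lambda g)=\lambda T(|\lambda|^{m-1}t)g . \tag{8}$$
Differentiating the second relation at $\lambda=1$ and using the first, we recover the Bénilan–Crandall estimate [3]:
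$$(m-1)\,t\,\|S(t)\Delta g\|^m\le2\|g\| . \tag{9}$$

Let $C_b^\infty$ be the space of bounded smooth functions with all derivatives bounded. We measure weak smallness by the seminorms
$$[g]_k=\sup\Big\{\Big|\int g\Delta\varphi\,dx\Big|:\ \varphi\in C_c^\infty(B_k),\ \|\varphi\|_{C^3}\le1\Big\},$$
which vanish on constants.

**Proposition 5 (One step of the cascade).** *There is $K=K(m)$ with the following property. For $\psi,\eta\in C_b^\infty$, $\varepsilon>0$ and $k\in\mathbb N$, there is $\Lambda<\infty$ such that, for arbitrarily small $t_*>0$, some $g\in C_b^\infty$ with $\|g\|\le\Lambda$ satisfies:*

(a) $[g-\psi]_k\le\varepsilon$;

(b) $\|T(t)g-T(t)\eta\|\le\varepsilon$ *for all $t\ge t_*$;*

(c) *for each $t\le t_*$ there is $\kappa\in[-K,K]$ with $[T(t)g-\psi-\kappa(\eta-\psi)]_k\le\varepsilon$.*

The building block is a periodic profile whose mean drifts.

**Lemma 4.** *There is a smooth $1$-periodic function $f$ of one variable, with mean zero, such that $F(s,\cdot)=T(s)f$ tends uniformly to $1$ as $s\to\infty$. Its mean $\bar F(s)$ satisfies $s\bar F'(s)\to0$.*

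*Proof of Lemma 4.* Let $f\in\mathcal B$ be any $1$-periodic function of one variable, with mean $\bar f$. Lemma 2 with $R=1$, $b=0$ and $p=m+1$ gives
$$\|\partial_y^2F(s)\|_{L^{m+1}(0,1)}\le Cs^{-1/(m-1)} .$$
Hence the oscillation of $F(s)$ tends to zero, and $|\bar F'(s)|\le Cs^{-m/(m-1)}$. Thus $F(s)$ converges uniformly to a constant $\ell(f)$. By (8), the functional $\ell$ is $1$-Lipschitz and $\ell(\lambda f)=\lambda\ell(f)$.

Suppose that $\ell(f)=\bar f$ for all smooth $f$, and therefore for all $f$. Then $\bar F(s)=\ell(F(s))=\ell(f)$ is constant. So $\int_0^1\Phi(f'')\,dy=\bar F'(0)=0$ for every smooth $f$. This fails if $f''$ approximates the function that equals $2$ on a third of the period and $-1$ elsewhere.

Hence some smooth $f$ has $\ell(f)\ne\bar f$. We replace it by $(f-\bar f)/(\ell(f)-\bar f)$. ∎

*Proof of Proposition 5.* *Step 1. The ansatz.* The function $H(s)=\bar F(s)+(m-1)s\bar F'(s)$ is continuous on $[0,\infty)$ and has a limit at infinity. Thus $K=\sup|H|$ is finite, and $\sup_s|H(\lambda s)-H(s)|\to0$ as $\lambda\to1$.

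Put $a(x)=A+\eta(x)-\psi(x)$ with a large constant $A$. Note that $\partial_a\big(a\bar F(a^{m-1}\tau)\big)=H(a^{m-1}\tau)$. We can therefore fix $A$ such that $a\ge1$ and
$$\big[a\bar F(a^{m-1}\tau)-H(A^{m-1}\tau)(\eta-\psi)\big]_k\le\varepsilon/2\qquad\text{for all }\tau\ge0 . \tag{10}$$
Next fix $\tau_0>0$ with $\sup_{x,y}a(x)\,|F(a(x)^{m-1}\tau_0,y)-1|\le\varepsilon/2$. For small $h>0$, define
$$g_h(x)=\psi(x)-A+a(x)f(x_1/h),\qquad t_*=h^{2m}\tau_0 .$$
The norm $\|g_h\|$ is bounded by some $\Lambda$ independent of $h$. Since $f$ has mean zero, (a) holds for small $h$.

*Step 2. The fast dynamics.* We claim that, as $h\to0$,
$$\sup_{\tau\le\tau_0}\ \sup_x\Big|T(h^{2m}\tau)g_h(x)-\psi(x)+A-a(x)F\big(a(x)^{m-1}\tau,x_1/h\big)\Big|\longrightarrow0 . \tag{11}$$
Consider any sequences $h\to0$ and $x_h\in\mathbb R^N$. After extraction, $a(x_h)\to a_0$ and $(x_h)_1/h\to y_0$ modulo $1$. The functions
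$$r_h(\tau,y)=h^2\big(S(h^{2m}\tau)\Delta g_h\big)(x_h+hy)$$
solve (1). Their data are uniformly bounded and converge pointwise to $a_0f''(y_0+y_1)$. By (A1) and (A4),
$$r_h(\tau,0)\to a_0\,\partial_y^2F(a_0^{m-1}\tau,y_0)$$
boundedly, for each $\tau>0$. Therefore, uniformly for $\tau\le\tau_0$,
$$T(h^{2m}\tau)g_h(x_h)-g_h(x_h)=\int_0^\tau\Phi(r_h(s,0))\,ds\longrightarrow a_0\big(F(a_0^{m-1}\tau,y_0)-f(y_0)\big).$$
This proves (11).

*Step 3. Conclusion.* By (11) and the choice of $\tau_0$, we have $\|T(t_*)g_h-\eta\|\le\varepsilon/2+o(1)$. Also $\|T(t_*)\eta-\eta\|\to0$. So (b) holds at $t=t_*$, and by (8) at all later times.

The function $a(x)F(a(x)^{m-1}\tau,y)$ is periodic in $y$ and uniformly continuous for $\tau\le\tau_0$. Replacing its value at $y=x_1/h$ by its mean in $y$ therefore costs $o(1)$ in $[\cdot]_k$, uniformly in $\tau\le\tau_0$. Now (10) and (11) give (c), with $\kappa=H(A^{m-1}\tau)$. ∎

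*Proof of Theorem 3(ii).* *Step 1. Construction.* The Laplacian maps $\mathcal D'(\mathbb R^N)$ onto itself. By cutting off and mollifying a preimage of $\zeta$, we find $\psi_k\in C_c^\infty$ with $\Delta\psi_k\to\zeta$.

Fix $g_0\in C_c^\infty$ with $\Delta g_0\neq\zeta$, and fix $\varepsilon\in(0,1)$. Given $g_k$, apply Proposition 5 with $\psi=\psi_{k+1}$, $\eta=g_k$, tolerance $2^{-k-1}\varepsilon$ and seminorm $[\cdot]_{k+1}$. This yields a bound $\Lambda_k$, a time $t_k$ and a function $g_{k+1}$. Since $t_k$ can be chosen after $\Lambda_k$, we may require
$$t_0\le\varepsilon,\qquad t_{k+1}\le t_k/2,\qquad\Lambda_k+1\le|\log t_k| .$$
By (b), $\|T(t)g_j-T(t)g_k\|\le2^{-k}\varepsilon$ for $j>k$ and $t\ge t_k$. Thus $W(t)=\lim_jT(t)g_j$ exists for all $t>0$.

*Step 2. Size.* For $t\in[t_{k+1},t_k]$ and $j>k$, we have $\|T(t)g_j\|\le\Lambda_k+1\le|\log t|$. For $t\ge t_0$, we have $\|T(t)g_j\|\le\|g_0\|+1$. Applying (9) from time $t/2$ gives
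$$t\,\|S(t)\Delta g_j\|^m\le C\big(1+\|g_0\|+|\log t|\big)\qquad\text{whenever }t\ge2t_j .$$
By (A4), $\rho=\Delta W$ is a locally uniform limit of these solutions. So it is a solution with the required bound.

*Step 3. Trace.* Fix a test function $\varphi$, and let $t\in[t_{k+1},t_k]$ with $k$ large. Replace $W(t)$ by $T(t)g_{k+1}$, use (c), and then use (a) for $g_k$. For some $|\kappa|\le K$, we get
$$\int\rho(t)\varphi\,dx=\int\psi_{k+1}\Delta\varphi\,dx+\kappa\int(\psi_k-\psi_{k+1})\Delta\varphi\,dx+O(2^{-k}).$$
The right-hand side tends to $\zeta(\varphi)$.

*Step 4. Multiplicity.* For $t\ge\varepsilon$ we have $\|W(t)-T(t)g_0\|\le\varepsilon$. If the construction produced only finitely many solutions as $\varepsilon\downarrow0$, one of them would equal $S(t)\Delta g_0$ for all $t>0$. Its trace would then be $\Delta g_0\ne\zeta$, a contradiction. ∎

## Appendix: The deterministic Cauchy problem

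We state the known results used above. For $f\in L^1_{\rm loc}(\mathbb R^N)$ and $r\ge1$, let
$$\mathcal N_r(f)=\sup_{R\ge r}R^{-N-2/(m-1)}\int_{B_R}|f|\,dx,\qquad X_0=\Big\{f:\lim_{r\to\infty}\mathcal N_r(f)=0\Big\}.$$
The first two statements are due to Bénilan, Crandall & Pierre [4]; see also [24, Ch. 12]. The third is standard [24], and the fourth is due to DiBenedetto [13]. Uniqueness for bounded data with integrable difference goes back to Brezis & Crandall [6].

**(A1) Well-posedness.** For $f\in X_0$, equation (1) has a global distributional solution $S(\cdot)f\in C([0,\infty);L^1_{\rm loc})$ with datum $f$. The maps $S(t)$ form an order-preserving semigroup on $X_0$, which fixes constants. They commute with translations, with the change of sign and with the scalings of (1). If $f_j\to f$ almost everywhere and $|f_j|\le g\in X_0$, then $S(t)f_j\to S(t)f$ in $L^1_{\rm loc}$.

**(A2) Smoothing.** For $r\ge1$ and $0<t\le c\,\mathcal N_r(f)^{1-m}$,
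$$\sup_{B_r}|S(t)f|\le Ct^{-N\alpha}r^{2/(m-1)}\mathcal N_r(f)^{2\alpha}.$$

**(A3) Periodic data.** On bounded functions on a torus, $S(t)$ conserves the integral and is a contraction in $L^1$. For $p\ge2$, $v=|\rho|^{(p+m-3)/2}\rho$ and $0\le s<t$,
$$\int|\rho(t)|^p\,dx+c_p\int_s^t\!\!\int|\nabla v|^2\,dx\,dt'\le\int|\rho(s)|^p\,dx .$$

**(A4) Continuity.** If a family of these solutions is locally uniformly bounded in $(0,\infty)\times\mathbb R^N$, then it is locally equicontinuous there. In particular, the convergence in (A1) is locally uniform for $t>0$.

Finally, let $f$ be a random field whose law is invariant under $L^{-1}\mathbb Z^N$, with $L\ge1$. Summing over dyadic radii gives
$$\mathbb E\,\mathcal N_r(f)\le C\sum_{k\ge0}(2^kr)^{-2/(m-1)}\langle|f|\rangle\le Cr^{-2/(m-1)}\langle|f|\rangle . \tag{12}$$
Since $\mathcal N_r$ is nonincreasing in $r$, the datum (2) belongs to $X_0$ almost surely.
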